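\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Div}{div}
\newcommand{\Q}{\mathbb Q}
\newcommand{\K}{\mathbb K}
\newcommand{\G}{\mathbb G}
\newcommand{\OO}{\mathcal O}
\newcommand{\rddown}[1]{\left\lfloor{#1}\right\rfloor}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{conj}[subsection]{Conjecture}

\title[Abundance over abelian varieties in characteristic $p$]
{Abundance for varieties fibred over abelian varieties in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth projective variety in characteristic $p>0$ with a morphism to an
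abelian variety, and let $F$ be the generic fibre. We prove that if $K_F$ is abundant, then
so is $K_X$, and $\kappa(X)\ge\kappa(K_F)$. When $2\le\kappa(K_F)<\dim F$ we assume
that the Iitaka fibration of $F$ becomes separable over the perfect closure.
The geometric fibres may be arbitrarily singular, even non-reduced. In particular,
nonvanishing and abundance hold, in every dimension and every characteristic, for varieties
whose Albanese map has general fibres of dimension at most two.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

The ground field $k$ is algebraically closed of characteristic $p>0$. We call a $\Q$-divisor
$D$ \emph{abundant} if $\kappa(D)\ge 0$ and $h^0(\rddown{mD}+H)=O(m^{\kappa(D)})$ for every
divisor $H$. In particular $\kappa(D)=\kappa_\sigma(D)$. An abundant divisor on a generic fibre
$F$ is \emph{separably abundant} if its Iitaka fibration becomes separable over the perfect
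closure (see \ref{ss-abundant}). This is automatic if its Kodaira dimension is $0$, $1$ or $\dim F$.

\begin{thm}\label{t-main}
Let $X$ be a smooth projective variety and $B$ a $\Q$-boundary such that $(X,B)$ is strongly
$F$-regular (eg $B=0$). Let $X\to Z$ be a surjective morphism onto a normal projective variety
which has a generically finite morphism $Z\to A$ to an abelian variety, and let $F$ be the generic
fibre of $X\to Z$. If $K_F+B_F:=(K_X+B)|_F$ is separably abundant, then $K_X+B$ is abundant and
$\kappa(K_X+B)\ge\kappa(K_F+B_F)$.

If in addition $Z$ is smooth, and at least one of $X\to Z$ and $Z\to A$ is separable onto its
image, then
$$
\kappa(K_X+B)\ge \kappa(K_F+B_F)+\kappa(Z).
$$
\end{thm}

\begin{cor}\label{c-main}
Let $(X,B)$ and $X\to Z\to A$ be as above, with no hypothesis on $F$ except $\dim F\le 2$.
If $K_X+B$ is pseudo-effective, then it is abundant. The first inequality of
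Theorem \ref{t-main} holds, and so does the second under the stated conditions on $Z$.
\end{cor}

The proof has three parts. In Section 3 we pass to the base $Y$ of the relative Iitaka fibration,
where $K_X+B$ is represented by a divisor $M$ which is big over $A$. As a substitute for the
canonical bundle formula we show that $M-\epsilon K_Y$ is weakly positive over $A$, in a suitable
sense, for small $\epsilon\ge0$. This is done by inserting Jacobian determinants into the trace
map of Frobenius. In Section 4 the small multiple of $K_Y$ allows us to take traces on $Y$ itself,
and the Fourier--Mukai transform then produces sections of $mM+P$ with $P\in\Pic^0$. These sections
map a finite cover of $Y$ birationally into a semi-abelian variety. In Section 5 we study the
stabiliser of the image, and we remove the twists $P$ using N\'eron--Tate heights. Neither
resolution of singularities nor the minimal model program is used for Theorem \ref{t-main}.

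Over $\mathbb C$, Birkar and Chen \cite{BC} proved that a klt pair which is of log general type over
a variety of maximal Albanese dimension has a good log minimal model and satisfies the Iitaka
inequality. Hu \cite{Hu} extended this to fibres with good minimal models, and Cao and P\u aun
\cite{CP} proved the inequality over abelian varieties for all fibres. Proofs of abundance and of the
Iitaka conjecture in characteristic zero have now appeared \cite{OA1,OA2}.

In characteristic $p$ the Iitaka inequality for the generic fibre is false in general \cite{CEKZ},
and so is generic vanishing \cite{HK}. Hacon, Patakfalvi and Zhang \cite{HP,HPZ} treated varieties of
maximal Albanese dimension, and Zhang \cite{Zh} proved abundance for threefolds with non-trivial
Albanese map when $p>5$. The results closest to ours in arbitrary dimension are the following.
Ejiri studied fibrations over bases of maximal Albanese dimension whose generic fibre has a
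finitely generated canonical ring with enough Frobenius stable sections \cite{Ej1}, and also their
numerical Kodaira dimension \cite{Ej2}. Baudin \cite[Theorem F]{Ba} proved
$\kappa(K_X+B)\ge\kappa(K_F+B_F)$ over an abelian variety, assuming that $\kappa(K_X+B)\ge0$ and that
$F$ has a nonzero Frobenius stable pluricanonical section. Fan and Zhang \cite{FZ} proved abundance
when $K_X\equiv0$. Theorem \ref{t-main} needs no Frobenius stable sections and no nefness, and
nonvanishing is part of its conclusion. It applies, for instance, to fibres which are supersingular
K3 surfaces, cuspidal curves, or non-reduced schemes.

The result supports the following analogue of the case of the log Iitaka conjecture discussed in
\cite[Section 6]{BC}. We do not prove it in full, and Section 6 says what is missing.

\begin{conj}\label{conj}
Let $(X,B)$ be as in Theorem \ref{t-main}, and let $F$ be the generic fibre of a morphism from $X$ to
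an abelian variety. Then $\kappa(K_X+B)\ge\kappa(K_F+B_F)$.
\end{conj}

Several ideas are borrowed. The proof of Proposition \ref{p-lift} combines the induction of Siu and
P\u aun \cite{Pa}, the optimal twist argument of Viehweg and Popa--Schnell \cite{PS}, and the use of
traces in \cite{Pat,Ej1}. Lemma \ref{l-FM} is in the spirit of \cite{HP,Par}. The use of jets in
Section 5 follows Abramovich \cite{Ab}. The height argument plays the role that \cite{CKP} plays
in \cite{BC}.

%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminaries}

\subsection{Notation and conventions}
Divisors are Weil divisors on normal varieties, and their sections are regarded as rational
functions. We omit pullback symbols when the morphism is clear. The generic fibre of a morphism is
the scheme-theoretic fibre over the generic point of its image, and $\K$ denotes the function field of
that image. The letter $q$ always stands for a power $p^e$.

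A log smooth pair with coefficients in $[0,1)$ is strongly $F$-regular. Strong $F$-regularity is
preserved by localisation and by adding a small multiple of an effective divisor, and it descends
to a finitely generated field of definition.

Every projective variety $Y$ has a normal $\Q$-factorial projective birational model $Y_2\to Y$.
Indeed, by \cite[7.3, 7.4]{dJ} there is a purely inseparable alteration $Y_1\to Y$ where $Y_1$ is a
finite quotient of a smooth projective variety. If $k(Y_1)^q\subseteq k(Y)$, take for $Y_2$ the
normalisation in $k(Y)$ of the $e$-th Frobenius twist of $Y_1$.

\subsection{Abundant divisors and Iitaka fibrations}\label{ss-abundant}
Abundance and Kodaira dimension are unchanged if we pull back a $\Q$-Cartier divisor by a
generically finite surjective morphism and add an effective exceptional divisor. To see this, use
the Stein factorisation and embed torsion-free sheaves in direct sums of line bundles. Big divisors and
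semi-ample divisors are abundant.

Let $X\to Z\to A$ and $F$ be as in Theorem \ref{t-main}, with $\K$ the function field of the image of
$X$ in $A$. Let $D_F$ be a $\Q$-divisor on $F$ with $\kappa(D_F)\ge0$. The ratios of sections of the
divisors $mD_F$ generate a field over $\K$. Let $E$ be its algebraic closure in $k(X)$, which has
transcendence degree $\kappa(D_F)$ over $\K$. For $0\le e\le\infty$ put
$$
k(X)_e=k(X)\cdot\K^{1/p^e},
$$
and let $E_e$ be the algebraic closure of $E$ in $k(X)_e$. We say that $D_F$ is \emph{separably
abundant} if it is abundant and $k(X)_\infty/E_\infty$ is separable. In that case $k(X)_e/E_e$ is
separable for $e\gg0$, because a separating transcendence basis, and separable equations for
generators of $k(X)$, are defined at a finite level.

The separability condition holds if $k(X)/E$ is separable, in particular if $D_F$ is big. It holds if
$\kappa(D_F)=0$, since $E_\infty$ is then perfect. It holds if $\kappa(D_F)=1$ by Mac Lane's theorem:
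if a function field in one variable over a perfect field is algebraically closed in an extension,
then the extension is separable.

\subsection{The trace map}\label{ss-trace}
On a normal variety $X$ the Cartier operator gives maps
$\Tr^e\colon \Fr^e_*\OO_X(K_X+qL)\to\OO_X(K_X+L)$ with $\Tr^e(a^qu)=a\Tr^e(u)$. They commute with
\'etale base change.

Let $F$ be the generic fibre of a projective morphism from $X$. Suppose that $F$ is regular and
$(F,\Delta)$ is strongly $F$-regular. If $L$ is sufficiently ample, then for infinitely many $q$ the map
$$
\Tr^e\colon H^0(F,(1-q)K_F+qL-N)\to H^0(F,L)
$$
is surjective for every integral divisor $0\le N\le(q-1)\Delta$. We recall the standard argument
(cf.\ \cite{Pat}). For some $q_0=p^{e_0}$ and $\Delta'=\lceil(q_0-1)\Delta\rceil/(q_0-1)$, the map
$\Fr^{e_0}_*\OO_F((1-q_0)(K_F+\Delta'))\to\OO_F$ is surjective. By Fujita vanishing for its kernel,
it is surjective on sections after twisting by $L+(q-1)(L-K_F-\Delta')$ for any power $q$ of $q_0$.
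Now compose these maps.

\begin{lem}\label{l-isogeny}
Let $Y\to A$ be a morphism from a normal projective variety to an abelian variety, and let $A'\to A$ be
an isogeny. Let $\pi\colon Y'\to Y$ be the normalisation of a component of
$(Y\times_AA')_{\rm red}$. Then $\pi^*K_Y-K_{Y'}$ is linearly equivalent to an effective divisor.
\end{lem}

\begin{proof}
We can factor the isogeny into \'etale ones, for which the claim is clear, and ones of height one. In
the latter case $Y$ is the quotient of $Y'$ by a foliation $\mathcal F\subseteq T_{Y'}$, and
$\pi^*K_Y-K_{Y'}\sim-(p-1)c_1(\mathcal F)$ by \cite{Ek}. Since $k(Y')$ is generated over $k(Y)$ by
functions from $A'$, the sheaf $\mathcal F$ injects into the pullback of the trivial bundle $T_{A'}$.
Hence $-c_1(\mathcal F)$ has a nonzero section.
\end{proof}

\begin{lem}\label{l-bounded}
Let $g\colon \tilde X\to Y$ be a surjective morphism of normal projective varieties with geometrically
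integral generic fibre $G$. Let $L$ be a $\Q$-divisor on $\tilde X$ with $L|_G\ge0$. Define a
$\Q$-divisor $M$ on $Y$ by
$$
\operatorname{coeff}_{\mathfrak p}M=\min_{S}\,
\operatorname{coeff}_SL/\operatorname{coeff}_Sg^*\mathfrak p,
$$
where $S$ runs over the prime divisors mapping onto the prime divisor $\mathfrak p$. Let $\ell$ run
over the positive integers with $\ell L$ and $\ell M$ integral, and let $H\ge0$ be a divisor such that
$h^0(G,\ell L+H)$ is bounded. Then there are a divisor $H_Y$ and a $k(Y)$-linear isomorphism
$$
(\phi_1,\dots,\phi_r)\colon \textstyle\bigcup_\ell H^0(G,\ell L+H)\to k(Y)^r,\qquad\phi_1(1)=1,
$$
which maps $g_*\OO_{\tilde X}(\ell L+H)$ into $\OO_Y(\ell M+H_Y)^{\oplus r}$ for all $\ell$.
\end{lem}

\begin{proof}
The union equals $\mathcal U=H^0(G,\ell_0L+H)$ for some $\ell_0$. Let the $\phi_i$ be the coordinates
in a basis beginning with $1$. If no component of $L$ or $H$ maps onto $\mathfrak p$, then the stalk of
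$g_*\OO(\ell L+H)$ at $\mathfrak p$ lies in that of $g_*\OO(\ell_0L+H)$. On this fixed sheaf the
$\phi_i$ are regular at almost all $\mathfrak p$. So it is enough to bound the poles along a single
$\mathfrak p$.

Let $S$ attain the minimum, let $t$ be a uniformiser at $\mathfrak p$, and let $\hat R$ be the
completion of $\OO_{Y,\mathfrak p}$. The scheme $\tilde X\times_Y\operatorname{Spec}\hat R$ is
integral, and it is regular at the generic point of $S$. So $\operatorname{ord}_S$ defines a norm on
$\mathcal U\otimes\operatorname{Frac}\hat R$. Linear forms on a finite-dimensional normed space over a
complete field are bounded. For $u$ in the stalk of $g_*\OO(\ell L+H)$ we have
$\operatorname{ord}_S(t^{\ell\operatorname{coeff}_{\mathfrak p}M}u)\ge-\operatorname{coeff}_SH$,
and the bound follows.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%
\section{Lifting sections over abelian varieties}

Here we lift sections from the generic fibre at the price of a controlled twist, and deduce a weak
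canonical bundle formula. The base is arbitrary at first, because Section 5 also needs that case.

\subsection{A filtration}\label{ss-filtration}
Let $f\colon X\to S$ be a morphism of projective varieties with $X$ normal of dimension $n$, and let $F$
be its generic fibre. For a divisor $L$ on $X$ put $U(L)=H^0(F,L)$, a vector space over $\K$.

Fix a finite \'etale cover $\rho\colon S'\to S$ and a very ample divisor $\Xi$ on $S'$. For an integer
$t\ge0$, let $U_t(L)$ be the set of $u\in U(L)$ such that, at each generic point of $\rho^{-1}f(X)$,
the pullback of $u$ lies in the span of the global sections of
$\rho^*f_*\OO_X(L)\otimes\OO_{S'}(t\Xi)$. We have the following properties.

(a) The $U_t(L)$ are increasing $\K$-subspaces, equal to $U(L)$ for $t\gg0$. They are respected by
homomorphisms between direct image sheaves.

(b) $U_t(L)\cdot U_{t'}(L')\subseteq U_{t+t'}(L+L')$.

(c) For $q\gg0$, independently of $t$ and $L$,
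$$
\Tr^eU_t(K_X+qL)\subseteq U_{\lceil t/q\rceil+n+1}(K_X+L).
$$

Only (c) needs proof. Put $Z'=\rho^{-1}f(X)$ and $t'=\lceil t/q\rceil+n+1$. As $qt'-t\ge(n+1)q$, the
sheaf $\Fr^e_*\OO_{Z'}((qt'-t)\Xi)$ is globally generated for $q\gg0$, by Serre vanishing and
Castelnuovo--Mumford regularity. So every rational function on $Z'$ is a sum of terms $a^qw$ with
$w\in H^0(Z',(qt'-t)\Xi)$. If $z$ is a global section with twist $t\Xi$, then
$\Tr^e(a^qwz)=a\Tr^e(wz)$, and $\Tr^e(wz)$ is a global section with twist $t'\Xi$.

We call a divisor $\Gamma$ on $X$ \emph{admissible} if there are an integer $c\ge0$, a very ample
divisor $H_0$, and $0\ne\gamma\in U(\Gamma+cH_0)$ with the following property: for all $(S',\Xi)$, all
$L$ and $t$, and all $\tau\in U(L)$,
$$
\tau\, U(H_0)\subseteq U_t(L+H_0)\quad\Longrightarrow\quad
\tau^c\gamma\in U_{ct}(\Gamma+cL+cH_0).
$$
An effective divisor is admissible, with $c=0$ and $\gamma=1$.

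\begin{prop}\label{p-lift}
In the setting of \ref{ss-filtration}, suppose that $F$ is regular, $B\ge0$ is a $\Q$-divisor with
$(F,B_F)$ strongly $F$-regular, and $\Gamma$ is admissible. Let $\epsilon\ge0$ be a sufficiently small
rational number and $D'=K_X+B+\epsilon\Gamma$. Let $m\ge2$ be an integer with $mD'$ integral, and let
$\sigma\in U(mD')$. Then there is an effective Cartier divisor $H$ such that for each $(S',\Xi)$ there
is $t_0$ with
$$
\sigma^\ell\in U_{(n+2)m\ell+t_0}(\ell mD'+H)\qquad\text{for all }\ell\ge1.
$$
\end{prop}

\begin{proof}
\emph{Step 1.} Let $N$ be the zero divisor of the section $\gamma$ on $F$. We require that
$\epsilon c<\frac12$ and that $(F,B_F+\epsilon N)$ is strongly $F$-regular. Take $H$ sufficiently
ample and put $L=mD'+H$. Put
$$
a_0=\rddown{(q-1)\epsilon},\qquad a_1=\rddown{q/m},\qquad a_2=\rddown{q(1-1/m-\epsilon c)},
$$
$$
R_q=(1-q)K_X+qL-\rddown{(q-1)B}-a_0(\Gamma+cH_0).
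$$
Note that $ca_0+a_1+a_2\le q$, with bounded difference. By \ref{ss-trace},
$$
U(L)=\Tr^e\big(\gamma^{a_0}U(R_q)\big)
$$
for infinitely many $q$. Since $R_q=q(L-D'-\epsilon cH_0)$ up to a bounded divisor, we have
$$
R_q=a_0c(L-H_0)+a_1H+a_2L+R,
$$
where $R$ takes only finitely many values as $q$ varies.

The sections $\tau^c$ with $\tau\in U(L-H_0)$ have no common zero on $F$, and the same holds for $U(H)$
and for $U(L)$. By Zariski's finite generation theorem for base point free systems, $U(R_q)$ is
therefore spanned over $\K$ by products
$$
x\cdot\prod_{i=1}^{b_0}\tau_i^c\cdot\prod_{i=1}^{b_1}h_i\cdot\prod_{i=1}^{b_2}u_i,
\qquad \tau_i\in U(L-H_0),\quad h_i\in U(H),\quad u_i\in U(L).
$$
Here $x$ and the integers $a_i-b_i\ge0$ lie in finite sets independent of $q$.

\emph{Step 2.} Fix $(S',\Xi)$. For $\ell\ge0$, let $t_\ell\ge0$ be the least integer with
$\sigma^\ell U(L)\subseteq U_{t_\ell}(\ell mD'+L)$. Fix $\ell\ge1$. Multiplying the product above by
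$\sigma^{\ell q}\gamma^{a_0}$ gives
$$
x'\cdot\prod\big((\sigma^\ell\tau_i)^c\gamma\big)\cdot\prod(\sigma^\ell h_i)\cdot\prod(\sigma^\ell u_i),
$$
where $x'$ again lies in a finite set independent of $q$. By admissibility, the factors of the first
kind lie in $U_{ct_\ell}$. Those of the second kind lie in $U_{t_{\ell-1}}$, because
$\sigma h_i\in U(L)$. Those of the third kind lie in $U_{t_\ell}$. By (b), and since $B\ge0$, the
product lies in
$$
U_t\big((1-q)K_X+q(\ell mD'+L)\big)\quad\text{with}\quad
t\le q\Big(\big(1-\tfrac1m\big)t_\ell+\tfrac1mt_{\ell-1}\Big)+O(1).
$$
Thus this space contains $\sigma^{\ell q}\gamma^{a_0}U(R_q)$, whose trace is $\sigma^\ell U(L)$.
Applying (c) and letting $q\to\infty$, we get
$$
t_\ell\le\big(1-\tfrac1m\big)t_\ell+\tfrac1mt_{\ell-1}+n+2 .
$$
Hence $t_\ell\le t_{\ell-1}+(n+2)m$. Finally, $\sigma^\ell\in\sigma^{\ell-1}U(L)$.
\end{proof}

\subsection{Liftable divisors}\label{ss-liftable}
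Now let $S=A$ be an abelian variety, and let $\Theta$ be three times an ample divisor on $A$. For $j$
prime to $p$, write $U^j_t$ for the filtration given by $\rho=[j]\colon A\to A$ and $\Xi=\Theta$.

We call a $\Q$-divisor $L$ \emph{liftable} if, for each $m\ge1$ with $mL$ integral and each
$\sigma\in U(mL)$, there are an integer $c$ and a divisor $H\ge0$, both independent of $j$, such that
$$
\sigma^\ell\in U^j_{c\ell+t(j)}(\ell mL+H)\qquad\text{for all }\ell\ge0\text{ and all }j,
$$
where $t(j)$ is independent of $\ell$. By (a) and (b), it suffices to check this for some power of
$\sigma$. If $L$ is liftable and $\Q$-Cartier and some $U(mL)\ne0$, then $L$ is pseudo-effective.
Indeed, $[j]^*\Theta\equiv j^2\Theta$, so $mL+cj^{-2}\Theta$ is pseudo-effective for all $j$.

\begin{lem}\label{l-jacobian}
Let $(X,B)$ be as in Theorem \ref{t-main} and let $X\to A$ be a morphism. Let $\pi\colon X_1\to X$ be
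the normalisation in $k(X)_e$, where $0\le e<\infty$, and let $\tilde X\to X_1$ be a birational morphism
from a normal projective variety. Let $g\colon\tilde X\to Y$ be a separable surjective morphism onto a
normal $\Q$-factorial projective variety with $\K^{1/p^e}\subseteq k(Y)$. Assume that $g$ sends points
of codimension one to smooth points. Let $C$ be the $\Q$-divisor on $X$ such that $\pi^*C$ is the
pushdown of $g^*K_Y$. Then $K_X+B-\epsilon C$ is liftable for all small rational $\epsilon\ge0$.
\end{lem}

\begin{proof}
By Proposition \ref{p-lift}, it suffices to show that $r(K_X+B-C)$ is admissible for some $r>0$.
Let $d=\dim X-\dim Y$. For local sections $u_0,\dots,u_d$ of a divisor $L$ on $X$, consider
$$
\sum_i(-1)^iu_i\,du_0\wedge\dots\wedge\widehat{du_i}\wedge\dots\wedge du_d\in\Omega^d_{k(X_1)/k(Y)}.
$$
This is $k(Y)$-multilinear, and multiplying all the $u_i$ by $\tau$ multiplies it by $\tau^{d+1}$.
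It is therefore a local section of $K_{\tilde X}-g^*K_Y+(d+1)L$. Push it down to $X_1$ and multiply by
a nonzero section of $\pi^*K_X-K_{X_1}$, which exists by Lemma \ref{l-isogeny} applied to a Frobenius
isogeny. We obtain a local section $J(u)$ of $\pi^*(K_X-C+(d+1)L)$, and $J(u)^{p^e}\in k(X)$.

Take $r$ divisible by $p^e$ with $rB$ and $rC$ integral, and put $c=r(d+1)$. Suppose that all the $u_i$
lie in $U_t(L)$. The construction commutes with \'etale base change of $A$. By multilinearity, the
pullback of $J(u)^r=(J(u)^{p^e})^{r/p^e}$ is a linear combination of products of $r/p^e$ factors
$J(z)^{p^e}$, where each $z$ is a tuple of global sections with twist $t\Xi$. Hence
$$
J(u)^r\in U_{ct}\big(r(K_X+B-C)+cL\big).
$$
Since $k(X_1)=k(X)\cdot k(Y)$ is separable over $k(Y)$, there are sections $h_0,\dots,h_d$ of a very
ample divisor $H_0$ on $X$ with $\gamma:=J(h)^r\ne0$. Taking $u_i=\tau h_i$ proves admissibility.
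\end{proof}

\begin{thm}\label{t-cbf}
Under the assumptions of Theorem \ref{t-main}, there are a normal $\Q$-factorial projective variety $Y$
of dimension $\kappa(K_F+B_F)+\dim Z$, a surjective morphism $Y\to Z$, and a $\Q$-divisor $M$ on $Y$
which is big over $A$, such that:

$(1)$ if $M$ is abundant, then $K_X+B$ is abundant and $\kappa(K_X+B)=\kappa(M)$;

$(2)$ $M-\epsilon K_Y$ is liftable for all small rational $\epsilon\ge0$;

$(3)$ under the additional assumptions of Theorem \ref{t-main}, so is $M-\epsilon K_Z$.
\end{thm}

\begin{proof}
\emph{Step 1.} Choose $D\sim_\Q K_X+B$ with $D|_F\ge0$, and choose $e$ with $k(X)_e/E_e$ separable.
Let $X_1$ be the normalisation of $X$ in $k(X)_e$. By flattening, there are a $\Q$-factorial projective
model $Y\to Z$ of $E_e$, a birational morphism $\tilde X\to X_1$ from a normal projective variety, and an
equidimensional morphism $g\colon\tilde X\to Y$. Its generic fibre $G$ is geometrically integral.

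Let $\mu\colon\tilde X\to X$ be the induced morphism and let $C$ be as in Lemma \ref{l-jacobian}. Take a
$\mu$-exceptional divisor $N\ge0$ with $N\ge g^*K_Y-\mu^*C$, and put $\tilde D=\mu^*D+N$. Define $M$ from
$\tilde D$ as in Lemma \ref{l-bounded}. Equidimensionality gives $g^*M\le\tilde D$, so
$\kappa(M)\le\kappa(D)$. Since $D|_F\ge0$, the sections of $mD|_F$ lie in $k(Y)$, and they belong to
$U(mM)$ for divisible $m$. Hence $M$ is big over $A$.

\emph{Step 2.} We show that $h^0(G,\ell\tilde D+H)$ is bounded for each $H$. Suppose that it is at least
$r$ for some $\ell$. As $M$ is big over $A$, we can clear the poles which are vertical over $Y$. So
for some $\ell_0$ there are $r$ elements of $U(\ell_0\tilde D+H)$ linearly independent over $k(Y)$. Then
$$
\dim_\K U((\ell+\ell_0)\tilde D+H)\ge r\dim_\K U(\ell M).
$$
Put $\kappa=\kappa(D|_F)$. The left side is $O(\ell^\kappa)$, because $D|_F$ is abundant, and its
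leading growth does not depend on $\ell_0$. Also $\dim_\K U(\ell M)$ grows like a positive multiple of
$\ell^\kappa$. This bounds $r$. Lemma \ref{l-bounded} now gives
$h^0(\ell\tilde D+H)=O(h^0(\ell M+H_Y))$, which proves (1).

\emph{Step 3.} Let $\sigma\in U(m(M-\epsilon K_Y))$. Replacing $\sigma$ by a power, we may assume that
$m$ is sufficiently divisible and that $\sigma\in U(m(D-\epsilon C))$ on $X$. The divisor $D-\epsilon C$
is liftable by Lemma \ref{l-jacobian}. Let $H$ be the divisor attached to $\sigma$. Since
$\mu^*(D-\epsilon C)\le\tilde D-\epsilon g^*K_Y$, the form $\phi_1$ of Lemma \ref{l-bounded} maps the
direct image on $A$ of $\OO_X(\ell m(D-\epsilon C)+H)$ to that of $\OO_Y(\ell m(M-\epsilon K_Y)+H_Y)$.
It fixes $\sigma^\ell$, so (2) follows from \ref{ss-filtration}(a).

In the same way, (3) follows once $D-\epsilon K_Z$ is liftable. If $X\to Z$ is separable, apply
Lemma \ref{l-jacobian} with $e=0$ and $Y=Z$. If $Z\to A$ is separable onto its image, then
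$k(Z)\cdot\K^{1/p^e}=k(Z)^{1/p^e}$, and $k(X)_e$ is separable over this field for $e\gg0$. Apply
Lemma \ref{l-jacobian} to the smooth variety $Z^{1/p^e}$, whose canonical divisor is $\Q$-linearly
equivalent to the pullback of $p^{-e}K_Z$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%
\section{The nonvanishing}

Liftability gives sections only after small ample twists. We now remove these twists.

\begin{thm}\label{t-nv}
Let $a\colon Y\to A$ be a morphism from a normal $\Q$-factorial projective variety to an abelian variety.
Let $M$ be a $\Q$-divisor, big over $A$, such that $M-\epsilon K_Y$ is liftable for all small rational
$\epsilon\ge0$. Then there are an isogeny $A'\to A$, a cover $\pi\colon Y'\to Y$ as in
Lemma \ref{l-isogeny}, and nonzero sections
$$
s_i\in H^0(Y',m\pi^*M+P_i)\quad(0\le i\le r),\qquad s'\in H^0(Y',\pi^*(m'M-K_Y)+P'),
$$
where $m,m'>0$, the divisors $mM$ and $m'M$ are Cartier, and $P_i,P'\in\Pic^0(A')$. Moreover the
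$s_i/s_0$ generate $k(Y')$ over the function field of the image of $Y'$ in $A'$.
\end{thm}

A vector bundle on $A$ is translation invariant if and only if it is an iterated extension of elements of
$\Pic^0(A)$, and it is then a direct sum of twists of unipotent bundles \cite{Mu1}. Such bundles are
called \emph{homogeneous}. As $[p]^*$ kills $H^1(A,\OO_A)$, the pullback of a homogeneous bundle by a
suitable $[p^e]$ is a direct sum of elements of $\Pic^0(A)$. For a coherent sheaf $\mathcal E$ on $A$,
let $\mathcal E^h\subseteq\mathcal E$ be the sum of the images of all maps from homogeneous bundles.

\begin{lem}\label{l-FM}
Fix $\mathcal E$ and an integer $c$. For all large $j$ prime to $p$, every global section of
$[j]^*\mathcal E\otimes\OO_A(c\Theta)$ lies in $[j]^*\mathcal E^h\otimes\OO_A(c\Theta)$.
\end{lem}

\begin{proof}
Let $\mathcal P$ be the Poincar\'e bundle on $A\times\hat A$. Put
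$\mathcal C=Rp_{2*}(p_1^*\mathcal E\otimes\mathcal P)$. Its derived dual $\mathcal C^\vee$ lies in
non-positive degrees. Put $\mathcal Q(\mathcal E)=\mathcal H^0(\mathcal C^\vee)$. For a sheaf
$\mathcal N$ of finite length on $\hat A$,
$$
\Hom(\mathcal Q(\mathcal E),\mathcal N)=
H^0\big(A,\mathcal E\otimes p_{1*}(\mathcal P\otimes p_2^*\mathcal N)\big),
$$
and $p_{1*}(\mathcal P\otimes p_2^*\mathcal N)$ is homogeneous. So the right side is the same for
$\mathcal E$ and $\mathcal E^h$. As this holds for all $\mathcal N$, the natural map
$\mathcal Q(\mathcal E)\to\mathcal Q(\mathcal E^h)$ is an isomorphism.

Let $\hat L$ be a sufficiently ample line bundle on $\hat A$, and consider the vector bundle
$\mathcal W=R^{\dim A}p_{1*}(\mathcal P\otimes p_2^*\hat L^{-1})$. By Serre duality and Fujita vanishing,
$$
H^0(A,\mathcal E\otimes\mathcal W)\simeq H^0(\hat A,\mathcal C^\vee\otimes\hat L)^*
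\simeq H^0(\hat A,\mathcal Q(\mathcal E)\otimes\hat L)^*.
$$
The same holds for $\mathcal E^h$, and for all translates of $\hat L$. Translating $\hat L$ twists
$\mathcal W$ by an arbitrary $P\in\Pic^0(A)$. Hence
$H^0(\mathcal E\otimes\mathcal W\otimes P)=H^0(\mathcal E^h\otimes\mathcal W\otimes P)$ for all $P$.
Summing over the $j$-torsion points, we get
$$
H^0([j]^*(\mathcal E\otimes\mathcal W))=H^0([j]^*(\mathcal E^h\otimes\mathcal W)).
$$
So it suffices to show that $[j]^*\mathcal W\otimes\OO_A(-c\Theta)$ is globally generated for $j\gg0$.

By \cite[Proposition 3.11]{Mu2}, there is an isogeny $\varphi$ such that $\varphi^*\mathcal W$ is a direct
sum of ample line bundles. For $j\gg0$ and $0\le i\le\dim A$, the same is true of the pullback of
$\mathcal W'=[j]^*\mathcal W\otimes\OO_A(-(c+i)\Theta)$. Thus
$\mathcal W'\otimes P\otimes\varphi_*\OO$ has no higher cohomology for any $P$. Let $b$ be the largest
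integer with $H^b(\mathcal W'\otimes P)\ne0$ for some $P$. A twist of the homogeneous bundle
$\varphi_*\OO$ surjects onto this $P$ with homogeneous kernel, and the induced map on $H^b$ is
surjective. Therefore $b=0$, and Castelnuovo--Mumford regularity gives global generation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-nv}]
\emph{Step 1.} Let $y_1,\dots,y_N$ be a separating transcendence basis of $k(Y)/k$. Take for $K_Y$ the
divisor of $\frac{dy_1}{y_1}\wedge\dots\wedge\frac{dy_N}{y_N}$. Then $\Tr^e(y^\beta)=y^{\beta/q}$ if $q$
divides $\beta\in\mathbb Z^N$, and $\Tr^e(y^\beta)=0$ otherwise.

Choose $b$ large and divisible, so that $bM$ is Cartier and $bM-K_Y$ is liftable. As $M$ is big over $A$,
we may assume that there are:

$\bullet$ nonzero $\sigma_0,\dots,\sigma_N\in U(bM)$ with $\sigma_i/\sigma_0=y_i$;

$\bullet$ a finite set $\Sigma$ of nonzero elements of $U(bM)$ whose ratios generate $k(Y)$;

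$\bullet$ a nonzero $\eta\in U(bM-K_Y)$.

Let $H$ be the sum of the divisors attached to all these elements in \ref{ss-liftable}, enlarged so that
$H\ge K_Y$. Choose $0\ne w\in U(a_0bM+K_Y-H)$ for some $a_0>0$. The graded domain
$\bigoplus_\ell U(\ell bM)$ is algebraic over $k[\sigma_0,\dots,\sigma_N]$, where the $\sigma_i$ have
degree one. So after multiplying $w$ by a homogeneous element and increasing $a_0$, we may assume that
$w$ is a form of degree $a_0$ in the $\sigma_i$ with coefficients in $k$. We may also assume that some
monomial $\sigma^\alpha$ occurs in $w$ with coefficient $1$. Then $\Tr^e(w\sigma^{-\alpha})=1$ for $q>a_0$.

\emph{Step 2.} For $i\in\{1,2\}$ and $u\in\Sigma$, put
$$
z=\eta^iu\,\sigma_0\cdots\sigma_N,\qquad L_i=i(bM-K_Y)+(N+2)bM.
$$
The function $w\sigma^{-\alpha}z^q$ is $w$ times a monomial in $\eta,u,\sigma_0,\dots,\sigma_N$. By
liftability it lies in $U^j_{cq+t(j)}(K_Y+qL_i)$, where $c$ is independent of $j$ and $q$, and $t(j)$ is
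independent of $q$. Its trace is $z$. Taking $q\gg0$ in \ref{ss-filtration}(c), we obtain
$$
z\in U^j_{c+N+2}(K_Y+L_i)\qquad\text{for all }j.
$$
By Lemma \ref{l-FM}, $z$ lies in the generic stalk of $(a_*\OO_Y(K_Y+L_i))^h$.

\emph{Step 3.} We have $K_Y+L_1=(N+3)bM$ and $K_Y+L_2=(N+4)bM-K_Y$. After pullback by a suitable isogeny,
both sheaves $(a_*\OO_Y(K_Y+L_i))^h$ are quotients of direct sums of elements of $\Pic^0$. The summands
give sections on $Y'$ of twists of $\pi^*(K_Y+L_i)$, and the pullback of each $z$ is a linear combination
of these over the function field of the image of $Y'$. For $i=1$ the nonzero ones are the required
$s_0,\dots,s_r$, and $i=2$ gives $s'$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of the main theorem}

\begin{lem}\label{l-height}
Let $\mathcal Q\to T$ be a surjective morphism of normal projective varieties over $\overline{\mathbb F}_p$
whose generic fibre $Q$ is a torsor under an abelian variety. Let $\Xi$ be ample on $T$, and let
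$\mathcal P$ be a Cartier divisor on $\mathcal Q$ whose restriction $P$ to the geometric generic fibre is
algebraically trivial. If $c\,\Xi-\mathcal P$ is pseudo-effective for some $c$, then $P$ is torsion.
\end{lem}

\begin{proof}
We may assume $\dim T>0$. Intersecting the closure of a closed point of $Q$ with a Cartier divisor
$\mathcal L$ and with $\Xi^{\dim T-1}$, and dividing by the degree of the point, defines a Weil height
$h_{\mathcal L}$. Identify the geometric generic fibre with an abelian variety. We use two facts from
N\'eron--Tate theory and the Lang--N\'eron theorem (see \cite[Section 9]{Co}). Every Weil height is
bounded on each coset of the torsion subgroup. Also $h_{\mathcal P}=\hat h+O(1)$ for a homomorphism
$\hat h$, which is nonzero unless $P$ is torsion, because the constant field is $\overline{\mathbb F}_p$.

Let $\mathcal H$ be ample on $\mathcal Q$. For each rational $\delta>0$ the divisor
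$c\,\Xi-\mathcal P+\delta\mathcal H$ is big. So $h_{\mathcal P}\le c\,\Xi^{\dim T}+\delta h_{\mathcal H}$
outside a proper closed subset. Each coset of the torsion subgroup is Zariski dense, and $\hat h$ is
constant on it. Letting $\delta\to0$ on each coset shows that $\hat h$ is bounded above. Hence $\hat h=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-main}]
\emph{Step 1.} We may assume $\dim Z>0$. Take $Y$ and $M$ from Theorem \ref{t-cbf}, and take
$\pi\colon Y'\to Y$, $A'$ and $s'$ from Theorem \ref{t-nv}. We write $M$ also for its pullbacks.

By a \emph{twisted section} we mean a nonzero section on $Y'$ of some $mM+P$, where $m>0$, $mM$ is Cartier
and $P\in\Pic^0(A')$. Call a prime divisor \emph{good} if some twisted section vanishes along it. The
ratios of two sections of the same $mM+P$, for all $m$ and $P$, form a subfield
$\mathcal R\subseteq k(Y')$. It is finitely generated over $k$. A function lies in $\mathcal R$ if and only
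if all its poles are good.

Choose twisted sections $s_i\in H^0(mM+P_i)$, $0\le i\le r$, consisting of those in Theorem \ref{t-nv}
together with three sections in the ratio $1:x:1+x$ for each of finitely many non-constant generators $x$
of $\mathcal R$. We reach a common degree $m$ by multiplying each group by a power of one of its members.
Let $Y^\circ\subseteq Y'$ be the open set where no $s_i$ vanishes.

The fibre product of the $\G_m$-torsors of the $P_i-P_0$ is a semi-abelian variety $\G$, an extension of
$A'$ by $\G_m^r$. The $s_i/s_0$ define a morphism $Y^\circ\to\G$ which is birational onto its image. Let
$W$ be the closure of the image, and let $\G_0$ be the reduced identity component of the stabiliser of $W$.
Write
$$
1\to T_0\to\G_0\to A_0\to0,
$$
with $T_0\subseteq\G_m^r$ a torus and $A_0$ an abelian variety. The map $A_0\to A'$ is finite. Put
$V=W/\G_0$. The generic fibre $W_\xi$ of $W\to V$ is a $\G_0$-torsor.

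For each of our generators, $x$ and $1+x$ are units on $W$. A unit on $\G_0$ is a constant times a
character, so a non-constant one takes the value $-1$. Hence $x$ is constant on cosets, and
$$
\mathcal R\subseteq k(V).
$$
We replace $Y'$ by a normal projective birational model, isomorphic over $Y^\circ$, which maps to
projective closures of $W$ and $V$.

\emph{Step 2. Every prime divisor of $Y'$ which does not come from a prime divisor of $W_\xi$ is good.}
By Lemma \ref{l-isogeny}, $\pi^*K_Y-K_{Y'}$ has a nonzero section $\beta$ on $Y^\circ$. If $\omega$ is a
nonzero section of $cK_{Y'}$ on $Y^\circ$, then $\omega(\beta s')^c(s_0\cdots s_r)^{c'}$ is a twisted
section for $c'\gg0$. So the zeros of $\omega$ are good, and the ratio of two such forms with the same $c$
lies in $\mathcal R$.

Divisors outside $Y^\circ$ are good by definition. Some invariant form of degree $\dim Y$ on $\G$ has
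nonzero pullback to $Y^\circ$, and this pullback vanishes along every divisor contracted by $Y^\circ\to W$.
So the contracted divisors are good.

It remains to treat divisors which do not dominate $V$. For a smooth point $w\in W$, the $l$-jet of $W-w$
at $0$ is a quotient of the fixed vector space $\OO_{\G,0}/\mathfrak m^{l+1}$. This gives a morphism from
the smooth locus of $W$ to a Grassmannian. Two points have the same image for all $l$ if and only if they
differ by an element of the stabiliser. By noetherianity one value of $l$ suffices, and then the image has
dimension $\dim V$. On the smooth locus of $Y^\circ$, the map is given by a generically surjective
homomorphism from the trivial bundle with fibre $\OO_{\G,0}/\mathfrak m^{l+1}$ to the bundle of principal
parts of order $l$. The determinant of the latter is a power of the canonical bundle. So the Pl\"ucker
coordinates are pluricanonical forms on $Y^\circ$, and their ratios lie in $\mathcal R$.

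It follows that $k(V)$ is algebraic over $\mathcal R$. The valuation of a divisor not dominating $V$ is
non-trivial on $k(V)$, hence on $\mathcal R$. Such a divisor is therefore good.

\emph{Step 3. No prime divisor $\Gamma$ of $W_\xi$ is good.}
Choose $b\in\G_0(k)$ with $\Gamma+b\ne\Gamma$. Over a finite separable extension of $k(V)$ the torsor
$W_\xi$ is trivial, and its line bundles come from $A_0$. By the theorem of the square, and after taking a
norm, a positive multiple of the nonzero divisor
$$
(\Gamma+b)+(\Gamma-b)-2\Gamma
$$
is the divisor on $W_\xi$ of a function $x\in k(Y')$. If $\Gamma$ were good, all the poles of $x$ would be
good by Step 2. Then $x\in\mathcal R\subseteq k(V)$, which is impossible.

\emph{Step 4. If $mM+P$ has a nonzero section $s$, then the pullback of $P$ to $A_0$ is torsion.}
The map $\Pic^0(A)\to\Pic^0(A')$ is surjective. Taking a norm, we may therefore assume that
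$P\in\Pic^0(A)$ and $s\in H^0(Y,mM+P)$. Represent $P$ and $\Theta\ge0$ by divisors whose supports do not
contain the image of $X$.

All our data, including $\tilde X$ and $\tilde D$ from the proof of Theorem \ref{t-cbf}, are defined over a
subfield $k_1\subseteq k$ which is finitely generated over $\overline{\mathbb F}_p$. In this step we regard
them as objects over $k_1$. Let $T$ be a normal projective model of $k_1$ over $\overline{\mathbb F}_p$,
with a very ample divisor $\Xi$. Extend $X\leftarrow\tilde X\to Y$ to morphisms
$\mathcal X\leftarrow\tilde{\mathcal X}\to\mathcal Y$ of normal projective varieties over $T$, such that $M$
and $\Theta$ extend to $\Q$-Cartier divisors $\mathcal M$ and $\varTheta$ on $\mathcal Y$.

For a large integer $a$, take $\theta\in H^0(A,\Theta-aP)$ not vanishing on the image of $X$, and put
$$
\sigma=s^a\theta\in H^0(Y,amM+\Theta).
$$
A power of $\sigma$ is a section on $X$ of a multiple of $D+\frac1{am}\Theta$. Apply
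Proposition \ref{p-lift} to $\mathcal X\to T$, with $S'=T$, with $\Gamma$ the closure of the pullback of
$\Theta$, and with $\epsilon=\frac1{am}$. Then pull back to $\tilde{\mathcal X}$ and apply the form $\phi_1$
given by Lemma \ref{l-bounded} for $\tilde{\mathcal X}\to\mathcal Y$ and a fixed extension of $\tilde D$.
Two extensions of a divisor differ by a vertical divisor, and a vertical divisor is bounded by the pullback
of a member of some $|c\,\Xi|$. We conclude that, for all sufficiently divisible $\ell$, the function
$\sigma^\ell$ is a $k_1$-linear combination of sections
$$
u\in H^0\big(\mathcal Y,\ \ell(am\mathcal M+\varTheta+c_1a\,\Xi)+\mathcal H_a\big).
$$
Here $c_1$ is independent of $a$ and $\ell$, and the effective Cartier divisor $\mathcal H_a$ is
independent of $\ell$.

The quotient $Q=W_\xi/T_0$ is an $A_0$-torsor over $k_1(V)$ which maps to $A$. The torus bundle
$W_\xi\to Q$ is given by line bundles $P_\chi$, indexed by the characters $\chi$ of $T_0$. Choose a normal
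projective model $T_2\to T$ of $k_1(V)$, with a very ample divisor $\Xi_2$. Choose a normal projective model
$\mathcal Q\to T_2$ of $Q$ on which $P$, $\Theta$ and the $P_\chi$ extend to Cartier divisors $\mathcal P$,
$\varTheta'$ and $\mathcal P_\chi$, additively in $\chi$. Let $\mathcal W\to\mathcal Q$ be the resulting
torus bundle. The dominant map $\mathcal W\dashrightarrow\mathcal Y$ is defined in codimension one.

Every divisor on $\mathcal W$ is linearly equivalent to a pullback from $\mathcal Q$. So there are a Cartier
divisor $\mathcal H'_a$ on $\mathcal Q$ and a nonzero section $\zeta$ of $\mathcal H'_a-\mathcal H_a$ on
$\mathcal W$. By Step 3, $s$ trivialises $mM+P$ on $W_\xi$ in codimension one. Therefore each
$\zeta u/s^{a\ell}$ is a section on $\mathcal W$ of the pullback of
$$
\mathcal L_\ell=\ell(\varTheta'-a\mathcal P+c_2a\,\Xi_2)+\mathcal H'_a,
$$
where $c_2$ is independent of $a$ and $\ell$.

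Now $H^0(\mathcal W,\mathcal L_\ell)=\bigoplus_\chi H^0(\mathcal Q,\mathcal L_\ell+\mathcal P_\chi)$. Fix
$\chi$ such that the $\chi$-component of $\zeta$ is nonzero. The function $\theta$ is $T_0$-invariant, and
$\zeta\theta^\ell$ is a $k_1$-linear combination of the $\zeta u/s^{a\ell}$. So one of the latter has a
nonzero $\chi$-component. Thus $H^0(\mathcal L_\ell+\mathcal P_\chi)\ne0$ for infinitely many $\ell$, with
$\chi$ fixed. Hence $\varTheta'-a\mathcal P+c_2a\,\Xi_2$ is pseudo-effective. Letting $a\to\infty$, so is
$c_2\Xi_2-\mathcal P$, and Lemma \ref{l-height} proves the claim.

\emph{Step 5.} We work over $k$ again. Let $\bar A$ be the cokernel of $A_0\to A'$. Let
$\psi\colon Y'\to\bar V$ be the morphism to a normal projective model of $V$, chosen so that $\bar V$ maps
to $\bar A$. By Step 4, every $P$ which occurs in a twisted section has a positive multiple pulled back from
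$\Pic^0(\bar A)$.

By Step 2, some twisted section vanishes on the pullback of an effective ample divisor of $\bar V$. Its twist
$P$ can be absorbed in that ample divisor. So $M$ is $\Q$-linearly equivalent to the sum of an effective
$\Q$-divisor and the pullback of an ample one. In particular $\kappa(M)\ge\dim V$.

Choose $b>0$ such that all the $bP_i$ come from $\bar A$. Using rational trivialisations from $\bar A$, we may
regard the $(s_i/s_0)^b$ as functions. Their poles are good, so they lie in $k(V)$. But $T_0\subseteq\G_m^r$
acts on them by the $b$-th powers of the coordinate characters. Hence $T_0$ is trivial, $\G_0=A_0$, and
$W_\xi$ is projective.

The generic fibre $Y'_\xi$ of $\psi$ maps birationally onto $W_\xi$. By Step 3, an effective $\Q$-divisor
$\Q$-linearly equivalent to $M$ restricts to an exceptional divisor of $Y'_\xi\to W_\xi$. So
$h^0(Y'_\xi,\ell M+H)$ is bounded for each $H$, and Lemma \ref{l-bounded} gives
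$h^0(Y',\ell M+H)=O(\ell^{\dim V})$. Thus $M$ is abundant with $\kappa(M)=\dim V$. By
Theorem \ref{t-cbf}(1), $K_X+B$ is abundant and
$$
\kappa(K_X+B)=\dim Y-\dim A_0=\kappa(K_F+B_F)+\dim Z-\dim A_0 .
$$

\emph{Step 6.} A general fibre of $\psi$ has image of dimension $\dim A_0$ in $A$, hence in $Z$. So
$\dim A_0\le\dim Z$, which gives the first inequality.

Under the additional assumptions, $M-\epsilon K_Z$ is pseudo-effective for small $\epsilon>0$, by
Theorem \ref{t-cbf}(3) and \ref{ss-liftable}. We may assume that $\kappa(Z)\ge0$ and $\dim A_0>0$. Restrict
to $Y'_\xi$ and push down to $W_\xi$. The pushdown of $M$ is $\Q$-linearly trivial, so that of $-K_Z$ is
pseudo-effective. Hence the pullback of a pluricanonical divisor of $Z$ has no component on $W_\xi$, and the
ratios of pluricanonical forms of $Z$ lie in $k(V)$. The general fibres of $\psi$ therefore map into fibres
of the Iitaka fibration of $Z$. This gives $\dim A_0\le\dim Z-\kappa(Z)$, and the second inequality follows.
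\end{proof}

\begin{proof}[Proof of Corollary \ref{c-main}]
If $K_F+B_F$ is not pseudo-effective, then neither is $K_X+B$, and there is nothing to prove. Otherwise the
klt pair $(F,B_F)$ has a good log minimal model. This is elementary for $\dim F\le1$. For surfaces over an
arbitrary field of characteristic $p$, it follows from the minimal model program and the abundance theorem of
Tanaka \cite{Ta1,Ta2}. So $K_F+B_F$ is abundant. Its Kodaira dimension is $0$, $1$ or $\dim F$, so it is
separably abundant, and Theorem \ref{t-main} applies.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%
\section{Relation with the log Iitaka conjecture in positive characteristic}

Theorem \ref{t-main} proves Conjecture \ref{conj} for separably abundant fibres, and in particular in relative
dimension at most two. The formula at the end of Step 5 gives a little more. If $\kappa(K_X+B)=0$, then
$\kappa(K_F+B_F)=0$ and $\dim A_0=\dim Z$, so the image of $X$ in $A$ is a translate of an abelian subvariety.
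Thus if $\kappa(X)=0$ and the general Albanese fibres have dimension at most two, the Albanese map is
surjective.

Two hypotheses separate the theorem from the conjecture. The first is abundance on $F$. It bounds the number of
sections on the fibres of $\tilde X\to Y$, and this is what allows the auxiliary divisor $H$ to be moved down
to $Y$. The analytic argument of \cite{CP} needs no such hypothesis, and we have no replacement for it.

The second is the separability of the Iitaka fibration of $F$, which is essential in Lemma \ref{l-jacobian}.
Inseparability over $A$ can be removed by a Frobenius base change without increasing the canonical divisor,
because $T_A$ is trivial. Lemma \ref{l-isogeny} does not extend in this form to a base change of $Y$. Besides
the cases in \ref{ss-abundant}, the hypothesis holds when $K_F+B_F$ is abundant of Kodaira dimension
$\dim F-1$ and $p\ge5$. Indeed, the counting argument in Step 2 of Theorem \ref{t-cbf}, applied with $e=0$,
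shows that the generic Iitaka fibre is then a regular curve of arithmetic genus at most one, and such a curve
is smooth for $p\ge5$ \cite{PW}. So in relative dimension three and for $p\ge5$, only abundance on $F$ is
needed.

Finally, abundance in this paper is a statement about the growth of sections. Unlike \cite{BC}, we do not
construct a minimal model of $(X,B)$.

%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
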